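# The Lagrangian rational homology spheres in $\mathbb{CP}^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Lagrangian submanifold of $\mathbb{CP}^3$ with $b_1=0$ is diffeomorphic to $\mathbb{RP}^3$ or to the Chiang Lagrangian. This settles, up to diffeomorphism, a question of Mikhalkin and Evans. The main new tool is a secondary Cardy relation, which constrains Lagrangians whose Floer cohomology vanishes.

## 1. Introduction

All Lagrangians are closed, connected and embedded.

Seidel [Se] and Biran [Bi] found restrictions on the topology of Lagrangians in $\mathbb{CP}^n$. For example, $H^1(L;\mathbb Z/(2n+2))\ne0$, and if $2H_1(L;\mathbb Z)=0$ then $L$ has the mod 2 cohomology groups of $\mathbb{RP}^n$. To test the limits of these results, Chiang [Chi] constructed a Lagrangian
$$L_\Delta=SU(2)/\Gamma_{12}\subset\mathbb{CP}^3,\qquad \Gamma_{12}=\mathbb Z/3\rtimes\mathbb Z/4 .$$
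It is a rational homology sphere with $H_1=\mathbb Z/4$. Evans and Lekili [EL1] computed its Floer cohomology.

Mikhalkin [Mik, Question 6.22] and Evans [Ev, Problem J.5] asked whether $\mathbb{CP}^3$ contains any Lagrangian rational homology sphere other than $\mathbb{RP}^3$ and $L_\Delta$. The best previous results that I know are the following.

* Konstantinov and Smith [KS] proved that a monotone Lagrangian in $\mathbb{CP}^3$ of minimal Maslov number 4 is diffeomorphic to $\mathbb{RP}^3$.
* Konstantinov [Ko2] (see also [Ev, §J.5]) proved that every other Lagrangian rational homology sphere in $\mathbb{CP}^3$ is a lens space or a prism manifold, with $H_1$ cyclic of order divisible by 4.

This leaves two infinite families of candidates. We exclude all of them except Chiang's.

**Theorem A.** *A Lagrangian $L\subset\mathbb{CP}^3$ with $b_1(L)=0$ is diffeomorphic to $\mathbb{RP}^3$ or to $L_\Delta$.*

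In particular, $\mathbb{RP}^3$ is the only Lagrangian lens space in $\mathbb{CP}^3$. No symmetry is assumed. We do not address uniqueness up to Hamiltonian isotopy.

The difficulty is that a hypothetical $L$ may have vanishing Floer cohomology, in which case the Fukaya category does not see it. If we record areas of curves by a variable $t$ and do not invert $t$, the Floer cohomology is instead a torsion $k[t]$-module. Theorem B (§3) computes the Euler characteristic of this module by counting holomorphic annuli.

Theorem B excludes all prism manifolds except Chiang's (§4). For a lens space, let $w$ be the number of Maslov 2 discs through a point. In §5 we reach a contradiction in three steps:

1. $w$ has no odd prime factor, by Theorem B.
2. $w$ is odd, by mirror symmetry in characteristic 2.
3. $w\neq\pm1$, by a 3-adic consequence of the open WDVV equations.

Besides standard monotone Floer theory, we use the results (Q1)–(Q3) stated in §2 and the result (Q4) stated in §5.3.

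## 2. Notation and quoted results

Put $X=\mathbb{CP}^3$ and scale $\omega$ so that $[\omega]=c_1(X)$. Let $L\subset X$ be a Lagrangian with $b_1(L)=0$, and put $\Gamma=\pi_1(L)$. A closed 3-manifold with $b_1=0$ is orientable, hence spin. Fix an orientation and a spin structure.

Let $\nu\in H^2(X,L;\mathbb Z)$ be the relative first Chern class, which is half the Maslov class. Since $H_1(L)$ is finite, $\omega=\nu$ on $H_2(X,L)$. Thus $L$ is monotone. A line has $\nu=4$, so there is a homomorphism
$$\kappa:\Gamma\to\mathbb Z/4,\qquad \kappa(\partial\beta)=\nu(\beta)\bmod 4 .$$

The signed sum of the boundaries of the Maslov 2 holomorphic discs through a generic point is a central element $\mathfrak w\in\mathbb Z[\Gamma]$. It is supported on $\kappa^{-1}(1)$. Let $w\in\mathbb Z$ be the sum of its coefficients.

Local systems have finite rank over a field $k$. Write $m_0(E)$ for the action of $\mathfrak w$ on a local system $E$, and call $E$ *null* if $m_0(E)=0$. The Floer differential for a pair of null systems squares to zero [Ko1]. Let $\mathbf 1$ be the trivial rank one system, and let $\epsilon$ be the one with holonomy $(-1)^\kappa$. Then
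$$m_0(\mathbf 1)=w,\qquad m_0(E\otimes\epsilon)=-m_0(E).$$

**(Q1)** (Konstantinov [Ko2].) The group $\Gamma$ is finite. By Perelman's theorem, $L\cong S^3/\Gamma$ for a free orthogonal action.

Let $T\subset X$ be the Clifford torus. Its disc potential is
$$\mathcal W=x+y+z+1/(xyz).$$
The critical points of $\mathcal W$ are $(\zeta,\zeta,\zeta)$ with $\zeta^4=1$, and the critical values are $4\zeta$. Write $T_\zeta$ for $T$ with the corresponding local system. The next two statements concern the $\mathbb Z/2$-graded monotone Fukaya category over an algebraically closed field of any characteristic.

**(Q2)** (Evans–Lekili [EL2, Corollary 7.2.1].) Each nonzero summand of the Fukaya category of $X$ is split-generated by some $T_\zeta$.

**(Q3)** (Smith [Sm1], [Sm2, Proposition 3.3].) The category split-generated by $T_\zeta$ is equivalent to the category of matrix factorizations of $\mathcal W-4\zeta$ over the completed local ring at $(\zeta,\zeta,\zeta)$.

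## 3. A secondary Cardy relation

In this section $\operatorname{char}k\ne2$.

### 3.1 Set-up and statement

We make three choices.

* A closed oriented 4-manifold $Z\subset X\setminus L$ with $\beta\cdot Z=\nu(\beta)$ for all $\beta\in H_2(X,L)$. Take the zero set of a generic section of $\det_{\mathbb C}TX$ extending the trivialization along $L$ given by the orientation.
* A function $f$ on $X$ which, on a Weinstein neighbourhood of $L$, is pulled back from a Morse function on $L$.
* A Morse function $H$ on $X$ with four critical points, none of them on $Z$.

For small $\delta>0$, the chords of $\delta f$ and the 1-periodic orbits of $\delta H$ are constant at critical points.

We use the usual monotone Floer set-up [Sh, §2]. Hamiltonian perturbation terms have size $O(\delta)$. Almost complex structures are domain-dependent, and equal one fixed generic structure along the boundary. All data, including $Z$, are generic and independent of the local systems.

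A solution $u$ of Floer's equation extends to a map of a compact surface with boundary on $L$, so $\nu(u)=u\cdot Z$ is defined. We count $u$ with its sign, its boundary holonomy and the weight $t^{\nu(u)}$, where $\deg t=2$.

Only finitely many families of domains occur below. With metrics that are standard on ends and necks, they have uniformly bounded geometry. The curvature of the perturbation is $O(\delta)$ and is supported on a region of bounded area. Hence $u$ has energy $\nu(u)+O(\delta)$. Together with the mean value inequality, this gives:

> **(E)** For small $\delta$, every solution has $\nu(u)\ge0$. For solutions with $\nu(u)=0$, the quantity $\sup|du|$ tends to $0$ uniformly as $\delta\to0$.

For null systems $E,F$ we obtain a $\mathbb Z$-graded Floer complex $C(E,F)$. It is a finitely generated free $k[t]$-module with generators in degrees $0,\dots,3$. Its reduction modulo $t$ computes $H^*(L;\operatorname{Hom}(E,F))$ [Oh, Ko1].

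There is a product $C(F,F)\otimes C(E,F)\to C(E,F)$ and a unit cocycle $e\in C^0(F,F)$. Multiplication by $e$ equals $\mathrm{id}+dR+Rd$ for some $k[t]$-linear map $R$.

The Floer complex $Q$ of $\delta H$ is free over $k[t]$ on generators $q_0,\dots,q_3$, with $\deg q_j=2j$ and zero differential. Counting cylinders with $u(0,0)\in Z$ defines $c:Q\to Q$. This is quantum multiplication by $c_1(X)$ [PSS], so
$$c(q_j)=\pm4q_{j+1}\quad(j<3),\qquad c(q_3)=\pm4t^4q_0. \tag{1}$$

**Theorem B.** *For null systems $E,F$, the cohomology of $C(E,F)$ is finite-dimensional over $k$. Let $\chi(E,F)\in\mathbb Z$ be its Euler characteristic.*

*There is an integer combination $\mathfrak g$ of conjugacy classes contained in $\kappa^{-1}(2)$ with the following property. For each null $F$ there are $\alpha_F,\beta_F\in k$ such that, for every null $E$,*
$$\chi(E,F)=\alpha_F\operatorname{tr}_E(\mathfrak g)+\beta_F\operatorname{rk}E\qquad\text{in }k .$$

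### 3.2 Curves with a marked arc

Let $S$ be a domain, or a one-parameter family of domains, with boundary labelled by null systems. Let $\lambda\subset S$ be an embedded arc. Each end of $\lambda$ either meets $\partial S$ transversally, or runs out a cylindrical end along the ray of angle $0$. Consider pairs
$$(u,z),\qquad u\text{ a solution on }S,\quad z\in\lambda,\quad u(z)\in Z .$$
The equation for $u$ does not depend on $z$. The space of pairs has dimension one less than the space of solutions $u$. In particular, if $u$ is rigid then $u(\lambda)$ misses $Z$.

**Lemma 1.** *In a one-dimensional space of pairs, the ends at which a bubble forms or $z$ approaches $\partial S$ have total weight zero.*

*Proof.* This is the Auroux–Kontsevich–Seidel argument [Au, §6]. The map $u$ moves in a two-dimensional space. A sphere bubble costs at least 8 dimensions, so none occurs.

A disc bubble costs at least 2 dimensions. If one occurs, it is therefore a single Maslov 2 disc $v$, and the rest of the limit is a rigid unbroken solution $u_0$ on a smooth domain. Since $u_0(\lambda)$ misses $Z$, the point $z$ lies on $v$. Hence $v$ is attached at an endpoint of $\lambda$. Conversely, $z$ can approach $\partial S$ only through such bubbling, because $Z\cap L=\emptyset$.

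By gluing at the boundary node, each triple $(u_0,v,z)$ with $v(z)\in Z$ is the limit of exactly one end. Fix $u_0$. Since $v\cdot Z=1$, summing over $(v,z)$ inserts the endomorphism $m_0$ into the boundary holonomy of $u_0$. This endomorphism is zero. ∎

The remaining ends are of three kinds:

* a strip breaks off at a boundary puncture;
* $z$ escapes along a cylindrical end, on a cylinder counted by $c$;
* the domain degenerates.

### 3.3 Proof of Theorem B

**Step 1: a contraction.** Take a disc with an interior input and a boundary output. Its rigid solutions define $I:Q\to C(F,F)$, and $I(q_0)$ is cohomologous to $\pm e$.

Join the interior puncture to the boundary by an arc, and let $I'$ count rigid pairs. Lemma 1 gives $I\circ c=\pm d\circ I'$. By (1), $c$ becomes invertible when $t$ is inverted. So there is an element
$$y\in C(F,F)[t^{-1}],\qquad \deg y=-1,\qquad dy=e .$$
Then $h=(y\,\cdot)-R$ satisfies $dh+hd=\mathrm{id}$ on $C(E,F)[t^{-1}]$. The cohomology of $C(E,F)$ is thus a finitely generated torsion module, so it is finite-dimensional over $k$.

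**Step 2: $\chi$ as a supertrace.** Let $d'=t\,\partial_td$, computed entrywise in the basis given by the chords. Thus $d'$ counts each rigid strip $u$ with the extra factor $u\cdot Z$. We claim that
$$\operatorname{Str}\big((y\,\cdot)\circ d'\big)=-\chi(E,F)\quad\text{in }k. \tag{2}$$

An endomorphism of $C(E,F)$ that has degree zero and is divisible by $t$ has zero diagonal entries. This applies to $Rd'$, so the left side of (2) equals $\operatorname{Str}(hd')$.

If we compute $t\partial_td$ in another homogeneous $k[t]$-basis, it changes by a commutator $[d,M]$, where $M$ has degree zero and is divisible by $t$. Since $\operatorname{Str}(h[d,M])=\pm\operatorname{Str}M=0$, we may use any such basis. We may also use any contraction. Indeed, two contractions differ by some $[d,M']$, and $\operatorname{Str}([d,M']d')=0$ because $dd'+d'd=0$.

By the graded Smith normal form, $C(E,F)$ is a direct sum of complexes with two generators $a,b$ and
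$$da=t^jb,\qquad j\ge0,\qquad \deg a-\deg b=2j-1. \tag{3}$$
Such a summand contributes $(-1)^{\deg b}j$ to $\chi$. With $hb=t^{-j}a$, it contributes $(-1)^{\deg a}j$ to $\operatorname{Str}(hd')$. This proves (2).

**Step 3: the open–closed image of $y$.** Let $S_O$ be a disc with a boundary input and an interior output, with an arc from the interior puncture to the boundary. Rigid solutions define $O:C(F,F)\to Q$, of degree 3. Rigid pairs define $K:C(F,F)\to Q$, of degree 4. Lemma 1 gives
$$c(O(y))=\pm K(dy)=\pm K(e).$$
By (E), $K(e)$ contains no negative power of $t$. It has degree 4, so it has no $q_3$ component. By (1), $O(y)$ has no $q_2$ component. Thus
$$O(y)=b_0\,t\,q_0+b_1q_1+b_3\,t^{-2}q_3, \tag{4}$$
where the $b_j\in k$ do not depend on $E$.

Next let $S_D$ be a disc with an interior input and no boundary puncture, again with an arc from the puncture to the boundary. Count rigid pairs, weighted by the trace of the boundary holonomy of $E$. This defines $D_E:Q\to k[t]$.

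A solution on $S_D$ with input $q_j$ has index $3-2j+2\nu$. Rigid pairs require index 1, so they have $\nu=j-1$. We conclude:

* $D_E(q_0)=0$, by (E).
* $D_E(q_1)=n\operatorname{rk}E$ for an integer $n$ independent of $E$. Indeed, by (E) the boundary loops are short, hence contractible.
* $D_E(q_3)=t^2\operatorname{tr}_E(\mathfrak g)$, where $\mathfrak g$ is the signed sum of the boundary loops. These loops have $\kappa=2$.

Combining this with (4) gives
$$D_E(O(y))=b_1n\operatorname{rk}E+b_3\operatorname{tr}_E(\mathfrak g). \tag{5}$$

**Step 4: annuli.** We use the family of annuli $A_r$, $r\in\mathbb R$, from the Cardy relation [Ab]. One boundary circle is labelled $F$ and has one input puncture. The other is labelled $E$ and has no puncture. We add an arc $\lambda_r$ joining the two circles.

* For $r\ll0$, take the domain of the product $C(F,F)\otimes C(E,F)\to C(E,F)$. Glue its output to its second input through a strip of length $|r|$. Let $\lambda_r$ be the middle cross-section of this strip.
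* For $r\gg0$, glue $S_O$ to $S_D$ through a cylinder of length $r$, so that their arcs join to form $\lambda_r$.

In between, interpolate the domains, arcs and perturbation data. Counting rigid triples $(r,u,z)$ defines $N_E:C(F,F)\to k[t]$. An annulus whose input is a generator of degree $i$ has index $2\nu-i$ for fixed $r$. Rigid triples have index 0, so $N_E$ has degree 0.

Now consider one-dimensional spaces of triples. Here $u$ has index 1. By Lemma 1, only the following ends contribute.

*(a) A strip breaks off at the input.* These ends give $N_E(dy)$.

*(b) $r\to-\infty$.* The limit consists of a solution on the product domain and a chain of strips. The chords miss $Z$, so $z$ lies on a nonconstant strip. The total index is 1. Hence there is exactly one nonconstant strip, it has index 1, and the solution on the product domain is rigid. Summing over $z$ weights the strip by its intersection number with $Z$. As in the usual Cardy relation, gluing an output to an input takes the supertrace. These ends give $\operatorname{Str}((y\,\cdot)\circ d')$.

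*(c) $r\to+\infty$.* The limit consists of a solution on $S_O$, a chain of cylinders, and a solution on $S_D$. The last has odd index, so it has index 1. Hence there are no nonconstant cylinders, and the solution on $S_O$ is rigid. The image of its arc misses $Z$, and so do the periodic orbits. Thus $z$ lies on $S_D$. These ends give $D_E(O(y))$.

We obtain
$$\operatorname{Str}\big((y\,\cdot)\circ d'\big)=\pm D_E(O(y))\pm N_E(e), \tag{6}$$
with signs independent of $E$.

**Step 5: the term $N_E(e)$.** The annuli counted by $N_E(e)$ have $\nu=0$, so by (E) their derivatives are uniformly small.

For $r\le0$, the arc $\lambda_r$ has bounded length and starts on the boundary. For small $\delta$ its image cannot reach $Z$, so these $r$ contribute nothing.

For $r\ge0$, the circle labelled $E$ has bounded length. For small $\delta$ its image is contractible in $L$, and the trace of its holonomy is $\operatorname{rk}E$.

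Hence $N_E(e)$ is $\operatorname{rk}E$ times a constant independent of $E$. Together with (2), (5) and (6), this proves Theorem B. ∎

### 3.4 Values of $\chi$

**Lemma 2.** *Let $E,F$ be null, and put $\mathcal H=H^*(L;\operatorname{Hom}(E,F))$.*

1. *If $\mathcal H=0$, then $\chi(E,F)=0$.*
2. *If $\mathcal H$ is $k$ in degrees $0$ and $3$ and zero otherwise, then $\chi(E,F)=2$.*
3. *If $\mathcal H$ is $k$ in each of the degrees $0,1,2,3$, then $\chi(E,F)\in\{1,2\}$.*

*Proof.* The generators of the summands (3) with $j\ge1$ form a basis of $\mathcal H$. In case 1 there are no such summands. In case 2 there is one, with $(\deg a,\deg b)=(3,0)$ and $j=2$. In case 3 the pairs of degrees are either $(1,0),(3,2)$ or $(3,0),(2,1)$. These give $\chi=1+1$ and $\chi=2-1$ respectively. ∎

*Example.* The Chiang Lagrangian has $w=\pm3$ [EL1], so $\mathbf 1$ and $\epsilon$ are null over $\mathbb F_3$. Here $\chi(\mathbf 1,\mathbf 1)=2$. The group $H^*(L_\Delta;\epsilon)$ is $\mathbb F_3$ in degrees 1 and 2, so $\chi(\epsilon,\mathbf 1)=-1$. Theorem B predicts that these agree modulo 3, and they do.

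## 4. Reduction to lens spaces

**Proposition 3.** *At most two irreducible complex representations of $\Gamma$ are null.*

*Proof.* By (Q1),
$$H^*(L;\operatorname{Hom}(E,F))=\operatorname{Hom}_\Gamma(E,F)\otimes H^*(S^3;\mathbb C).$$
By Lemma 2, the matrix $\chi(E,F)$ indexed by the null irreducible representations is twice the identity. By Theorem B, it has rank at most 2. ∎

**Suppose that $\kappa$ is not surjective.** Then $\kappa^{-1}(1)$ is empty, so $\mathfrak w=0$ and every representation is null. Thus $\Gamma$ has at most two conjugacy classes, and $|\Gamma|\le2$. Seidel's theorem $H^1(L;\mathbb Z/8)\ne0$ excludes the trivial group. Hence $L\cong\mathbb{RP}^3$. This recovers the three-dimensional case of [KS] for rational homology spheres.

**Suppose that $\kappa$ is surjective and $\Gamma$ is not cyclic.** By [Mil, Theorem 2], a noncyclic group acting freely and orthogonally on $S^3$ is the product of a cyclic group of coprime order with one of the following:

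* a generalized quaternion group $Q_{8n}$, with abelianization $(\mathbb Z/2)^2$;
* the binary octahedral or binary icosahedral group, with abelianization $\mathbb Z/2$ or $0$;
* a group $P'_{8\cdot3^j}$, with abelianization $\mathbb Z/3^j$;
* $\mathbb Z/n\rtimes\mathbb Z/2^j$, with $n\ge3$ odd, $j\geq 2$, and the generator acting by inversion.

Only the last family has $\mathbb Z/4$ as a quotient. So $\Gamma=\mathbb Z/n\rtimes\mathbb Z/P$ with $4\mid P$, and its abelianization is $\mathbb Z/P$.

The unique subgroup of index two is $\ker\epsilon$, and it is abelian. Hence $\Gamma$ has $P$ representations of dimension one. The remaining irreducible representations have dimension two and are induced from $\ker\epsilon$. There are $(n-1)P/4$ of them.

Each two-dimensional irreducible $E$ satisfies $E\otimes\epsilon\cong E$. The scalar $m_0(E)$ therefore equals its negative, so $E$ is null. Proposition 3 gives $(n-1)P/4\le2$. Thus $n=3$, $P=4$ and $\Gamma=\Gamma_{12}$.

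The group $\Gamma_{12}$ has just one faithful irreducible complex representation. It therefore has just one free orthogonal action on $S^3$, up to conjugacy in $O(4)$. Hence $L\cong L_\Delta$.

## 5. Lens spaces

It remains to exclude the case where $\Gamma$ is cyclic and $\kappa$ is surjective. Assume from now on that we are in this case. Then $L$ is a lens space, and $P=|\Gamma|$ is divisible by 4.

### 5.1 Odd primes

**Proposition 4.** *No odd prime divides $w$.*

*Proof.* Suppose that an odd prime $\ell$ divides $w$, and take $k=\mathbb F_\ell$. Then $\mathbf 1$ and $\epsilon$ are null. They have the same rank, and their characters agree on $\kappa^{-1}(2)$. Theorem B gives
$$\chi(\mathbf 1,\mathbf 1)\equiv\chi(\epsilon,\mathbf 1)\pmod \ell .$$

Give $L$ its standard cell structure, with one cell in each dimension. With coefficients in $\epsilon$, the first and last cellular differentials are $\pm2$. So $H^*(L;\epsilon)=0$, and $\chi(\epsilon,\mathbf 1)=0$. But $\chi(\mathbf 1,\mathbf 1)\in\{1,2\}$ by Lemma 2. This is a contradiction. ∎

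### 5.2 The prime 2

From now on we set $t=1$, and compute the $\mathbb Z/2$-graded ring $HF(L)$ with the pearl complex [BC].

Use a Morse function with four critical points $x_0,\dots,x_3$. Here $x_i$ has cohomological degree $i$, and its descending cell has dimension $3-i$. The maximum $x_0$ is the unit. Over $\mathbb Z$ the differential has the form
$$dx_1=Px_2+\theta x_0,\qquad dx_3=\theta'x_2+a\,x_0,\qquad dx_0=dx_2=0. \tag{7}$$
To see that $dx_2=0$, note that $dx_2$ is a multiple of $x_1$ and that $0=d^2x_1=P\,dx_2$.

Let $\gamma$ and $\gamma'$ be the signed sums of the boundaries of the Maslov 2 discs through the maximum and the minimum, respectively. By the definition of the pearl differential, and up to sign:

* $\theta$ is the intersection number of $\gamma$ with the 2-cell;
* the downward gradient flow carries $\gamma'$ to $\theta'$ times the 1-cell.

The nonzero class in $H^1(L;\mathbb F_2)$ is $\kappa\bmod2$. It takes the value $w$ on both $\gamma$ and $\gamma'$. Hence
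$$\theta\equiv\theta'\equiv w\pmod2. \tag{8}$$

**Proposition 5.** *The integer $w$ is odd.*

*Proof.* Suppose that $w$ is even, and let $k=\overline{\mathbb F}_2$. By (7) and (8), the class of $x_1$ in $HF(L;k)$ is nonzero. So the unit is nonzero, which forces $a$ to be even. Thus $d=0$ over $k$, and $\mathcal A=HF(L;k)$ has dimension two in each parity. We prove two contradictory statements about $\mathcal A$.

*First, $\mathcal A$ has no invertible odd element.* Let $\Lambda=k[\tau]/(\tau^4)=k[\mathbb Z/4]$. Let $E$ be the local system with fibre $\Lambda$ and holonomy $(1+\tau)^\kappa$. It is null, since $m_0(E)=w(1+\tau)=0$.

The pearl complex of the pair $(\mathbf 1,E)$ is $\mathcal A\otimes\Lambda$. Its differential is $\Lambda$-linear and has the form
$$d_E=\tau D+O(\tau^2).$$
From $d_E^2=0$ we get $D^2=0$. The Leibniz rule for the right action of $\mathcal A$, read modulo $\tau^2$, gives $D(bb')=D(b)b'$. So $D$ is left multiplication by $\xi=D(x_0)$.

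The Morse coefficients of $d_E$ from $x_0$ to $x_1$ and from $x_2$ to $x_3$ have the form $g-1$, up to units, where $g$ is the holonomy of a generator of $\Gamma$. Such a $g$ is an odd power of $1+\tau$. Therefore, up to nonzero scalars,
$$Dx_0=x_1,\qquad Dx_2\in x_3+k\,x_1 .$$
It follows that $\xi\ne0$ and that every odd element $\eta$ equals $Db$ for some $b$. Then $\xi\eta=D^2b=0$, so $\eta$ is not invertible.

*Second, $\mathcal A$ has an invertible odd element.* In characteristic 2 the only critical point of $\mathcal W$ is $(1,1,1)$. By (Q2) and (Q3), $\mathcal A$ is the graded endomorphism algebra of a matrix factorization of $\mathcal W$ over $k[[x-1,y-1,z-1]]$.

Change formal coordinates by $z=\rho^{-3}$, $x=\rho x'$, $y=\rho y'$. In characteristic 2 this gives
$$\mathcal W=\rho\Big(x'+y'+\frac1{x'y'}-3\Big)+\rho^{-3}(\rho-1)^4 .$$
The expression in brackets has an ordinary node at $(1,1)$. So there are formal coordinates $u,v,\sigma$, with $\sigma=\rho-1$, in which $\mathcal W=uv+\rho^{-3}\sigma^4$.

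Knörrer periodicity holds in every characteristic [So]. It identifies our category with that of matrix factorizations of $\rho^{-3}\sigma^4$ over $k[[\sigma]]$. Every object there is a direct sum of the factorizations
$$M_i=(\sigma^i,\rho^{-3}\sigma^{4-i}),\qquad i=1,2,3,$$
and
$$\dim\operatorname{Hom}^{\rm even}(M_i,M_j)=\min(i,j,4-i,4-j).$$
So the only object whose even endomorphisms have dimension two is $M_2$. Since $\rho$ is a unit, $M_2\cong M_2[1]$. This isomorphism is an invertible odd element of $\mathcal A$. ∎

Propositions 4 and 5 leave only $w=\pm1$.

### 5.3 The prime 3

We recall Welschinger's open Gromov–Witten invariants [We], in the conventions of Chen [Che].

Fix $\beta\in H_2(X,L)$, $m$ generic points of $L$, and generic cycles in $X\setminus L$ dual to even classes $\gamma_i\in H^*(X,L;\mathbb Q)$. Assume that
$$\nu(\beta)=m+\sum_i\big(\tfrac12\deg\gamma_i-1\big).$$
The invariant $\langle\gamma_1,\dots,\gamma_l\rangle_{\beta,m}$ is a signed count of finite sets of holomorphic discs, of total class $\beta$, which together meet these constraints. A set of $n$ discs is weighted by a sum over the trees having these discs as vertices. Each tree contributes the product, over its $n-1$ edges, of the linking numbers in $L$ of the corresponding boundaries. Inserting the class $\nu$ multiplies the count by $\nu(\beta)$.

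Linking numbers in $L$ lie in $\frac1P\mathbb Z$. When $l=0$, each disc must pass through one of the $m$ points, so $n\le m$. Therefore
$$\langle\,\rangle_{\beta,m}\in P^{1-m}\,\mathbb Z. \tag{9}$$

Define formal power series
$$\Phi_{\gamma_1,\dots,\gamma_l}(s)=-\sum_{\beta,m}\langle\gamma_1,\dots,\gamma_l\rangle_{\beta,m}\frac{s^m}{m!},$$
and write $\Phi$ when $l=0$. The classes $1,\nu,\nu^2,\nu^3$ restrict to a basis of $H^*(X;\mathbb Q)$. We use this basis to transfer the quantum product $*$ to their span, so that
$$\nu*\nu=\nu^2,\qquad\nu*\nu^2=\nu^3,\qquad\nu*\nu^3=256 .$$

The open WDVV equations are due to Solomon and Tukachinsky [ST]; see also [HH]. They were applied to $L_\Delta$ in [HKSSS]. We use Chen's version for Welschinger's invariants. Its hypotheses hold for every monotone Lagrangian rational homology sphere in a closed symplectic 6-manifold.

**(Q4)** ([Che, Corollary 1.3], first relation, with $l=2$ and coefficients in $\mathbb Q$.) For $\gamma_1,\gamma_2\in\{\nu,\nu^2,\nu^3\}$,
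$$\Phi_{\gamma_1*\gamma_2}'=\Phi_{\gamma_1}'\Phi_{\gamma_2}'-\Phi_{\gamma_1,\gamma_2}\,\Phi'' .$$

Two terms here are fixed by the conventions of [Che, §1.2] rather than by counting discs. One is $\Phi_1=s$. The other is the constant term of $\Phi_{\nu,\nu}$, which vanishes because our basis element of degree four is $\nu\cup\nu$.

Put $W=\Phi'$ and $W_j=W^{(j)}(0)$. Then $W_0=\pm w$. By (9), the numbers $B_j=P^jW_j$ are integers.

**Lemma 6.** *If $3\nmid w$, then $3\mid B_1$.*

*Proof.* Put $U=\Phi_{\nu^2}$ and $V=\Phi_{\nu^3}$. The rule for inserting $\nu$ gives
$$\Phi_\nu=sW,\qquad \Phi_{\nu,\nu}=s(sW)',\qquad \Phi_{\nu,\nu^2}=sU'+U,\qquad \Phi_{\nu,\nu^3}=sV'+2V .$$
With $\gamma_1=\nu$, the three equations (Q4) become
$$U'=W^2+sWW',\qquad V'=WU'-UW',\qquad 256=WV'-2VW'. \tag{10}$$

Write $U_j,V_j$ for the derivatives at $s=0$. The first two equations of (10) give
$$U_1=W_0^2,\qquad U_2=3W_0W_1,\qquad U_3=4W_1^2+4W_0W_2,$$
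$$V_1=W_0^3-U_0W_1,\qquad V_2=3W_0^2W_1-U_0W_2,\qquad V_3=7W_0W_1^2+3W_0^2W_2-U_0W_3 .$$
The third equation and its first two derivatives give
$$256=W_0V_1-2V_0W_1,$$
$$0=W_0V_2-W_1V_1-2V_0W_2,$$
$$0=W_0V_3-3W_2V_1-2V_0W_3 .$$
Substitute the values of $V_1,V_2,V_3$, and put $G=(W_0U_0+2V_0)/P$ and $Y=U_0/P$. We obtain
$$\begin{aligned}
B_1G&=W_0^4-256,\\
B_2G&=2W_0^3B_1+YB_1^2,\\
B_3G&=7W_0^2B_1^2+3YB_1B_2 .
\end{aligned}$$

Suppose that 3 divides neither $W_0$ nor $B_1$. Then $W_0^4\equiv256\pmod3$, so the first line gives $G\in3\mathbb Z_{(3)}$. The second line then gives $Y\in\mathbb Z_{(3)}$. The third gives $7W_0^2B_1^2\equiv0\pmod3$, a contradiction. ∎

**Lemma 7.** *We have $B_1=\pm(Pa-\theta\theta')$. In particular, if $3\mid B_1$ then $HF(L;\mathbb F_3)\ne0$.*

*Proof.* Up to sign, $W_1$ is Welschinger's count through two points, which we take to be the maximum and the minimum. It is the sum of two terms: the signed number of Maslov 4 discs through both points, and the signed linking number of $\gamma'$ with $\gamma$.

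By (7), over $\mathbb Q$ we have
$$d\Big(x_3-\frac{\theta'}Px_1\Big)=\Big(a-\frac{\theta\theta'}P\Big)x_0 .$$
Three kinds of pearl trajectory contribute to the coefficient on the right:

1. Maslov 4 discs through the minimum and the maximum;
2. downward gradient segments from $\gamma'$ to $\gamma$;
3. intersections of $\gamma$ with the 2-cell, weighted by $-\theta'/P$.

The downward flow of $\gamma'$ sweeps out a 2-chain joining $\gamma'$ to $\theta'$ times the 1-cell. The cancellation of the $x_2$ terms says that this chain, together with $-\theta'/P$ times the 2-cell, is a rational 2-chain bounded by $\gamma'$. The contributions 2 and 3 add up to its intersection number with $\gamma$, which is the linking number.

The sign of this term relative to contribution 1 is the same in the two theories. In both, it is the sign for which the jump in the linking number, when $\gamma'$ crosses $\gamma$, cancels the Maslov 4 disc created by gluing at the crossing [We, BC]. Hence $W_1=\pm(a-\theta\theta'/P)$.

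Finally, $Pa-\theta\theta'$ is, up to sign, the determinant of the map (7) from the odd part to the even part. ∎

**Lemma 8.** *If $HF(L;\mathbb F_3)\ne0$, then $w\equiv\pm4\pmod9$.*

*Proof.* By (Q2), $HF(T_\zeta,L;\overline{\mathbb F}_3)\ne0$ for some $\zeta$ with $4\zeta=w$ in $\overline{\mathbb F}_3$. Since $w$ is an integer, $\zeta=\pm1$. So $T_\zeta$ is defined over $\mathbb Z$.

The integral Floer group $CF(T_\zeta,L;\mathbb Z)$ is free of finite rank. Its Floer operator $\partial$ squares to the difference of the two disc counts [Sh, §2]:
$$\partial^2=\pm(w-4\zeta)\,\mathrm{id}.$$
Modulo 3 it is a complex with nonzero cohomology. Choose a cocycle modulo 3 that is not a coboundary, and a linear functional modulo 3 that is nonzero on this cocycle and vanishes on coboundaries. Lift them to an integral vector $v$ and an integral functional $\varphi$.

Then $\partial v$ and $\varphi\circ\partial$ are both divisible by 3, while $\varphi(v)$ is not. Hence 9 divides
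$$\varphi(\partial^2v)=\pm(w-4\zeta)\,\varphi(v),$$
and so $9\mid w-4\zeta$. ∎

**End of the proof of Theorem A.** By §4, it suffices to exclude lens spaces with $\kappa$ surjective. For such a lens space, Propositions 4 and 5 give $w=\pm1$. Lemmas 6 and 7 then give $HF(L;\mathbb F_3)\ne0$. Lemma 8 gives $w\equiv\pm4\pmod 9$, which is a contradiction. ∎
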